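# Hadwiger's illumination conjecture away from the cube, and an improvement of Rogers' bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex body in $\mathbb R^n$ can be illuminated by $O(2^n n\log\log n)$ directions, and every centrally symmetric one by $O(2^n n)$ directions. The previous bound in both cases was $O(2^n n\log n)$. We also prove the illumination conjecture for every convex body that does not resemble a cube. A body that needs more than $2^n/n$ directions must be extremal in the reverse isoperimetric inequality, and must have a cubical section of dimension $\sqrt n$, both up to powers of $\log n$. If it is unconditional, it must be within a power of $\log n$ of a box on all but $o(n)$ coordinates.

## 1. Introduction

A vector $d$ *illuminates* a boundary point $x$ of a convex body $K\subset\mathbb R^n$ if $x+td\in\operatorname{int}K$ for some $t>0$. Let $I(K)$ be the least number of vectors that together illuminate $\partial K$. It equals the least number of translates of $\operatorname{int}K$ that cover $K$. The Hadwiger–Boltyanski conjecture states that $I(K)\le 2^n$, with equality only for parallelotopes. Levi settled the planar case, and a proof for $n=3$ was recently announced [1].

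### Previous results

For centrally symmetric bodies, the best bound since the work of Rogers and Erdős–Rogers [9, 16] has been
$$I(K)\le 2^n\bigl(n\log n+n\log\log n+O(n)\bigr).\tag{1}$$
For general bodies, the classical bound of order $4^n\sqrt n\log n$ was improved in [12, 7]. In 2026 Gorodzha [11] proved (1) for all convex bodies.

The factor $n\log n$ is Rogers' bound for the density of a covering of space by translates of $K$. According to the preprint [15], that density can have order $n\log n$, even for symmetric bodies. So the order of (1) cannot be improved through a better general density bound.

In high dimensions the conjecture itself is known for special classes, such as belt bodies, bodies of constant width and 1-symmetric bodies; see [20] and the account in [17]. A body is *unconditional* if it is invariant under sign changes of the coordinates. For these bodies, Sun and Vritsiou [17] proved the conjecture in dimensions 3 and 4. In higher dimensions they proved it in several special cases, for example when a coordinate hyperplane projection is a box.

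### New results

The letters $c,C,C_0,C_1,\dots$ denote positive absolute constants. The values of $c$ and $C$ may change from line to line.

**Theorem 1.** *Every convex body $K\subset\mathbb R^n$, $n\ge3$, satisfies*
$$I(K)\le C\,2^n\,n\log\log n .$$
*If $K$ is centrally symmetric, then $I(K)\le C\,2^n\,n$.*

The *affine isoperimetric quotient* of $K$ is
$$\operatorname{iq}(K)=\min_{T\in SL_n}\frac{\operatorname{vol}_{n-1}(\partial (TK))}{\operatorname{vol}(K)^{(n-1)/n}}.$$
Its order ranges from $\sqrt n$, for the ball, to $n$, for the cube. The upper bound is Ball's reverse isoperimetric inequality [4].

**Theorem 2.** *Let $n\ge10$ and $s\ge\log n$, and put $\Delta=C_0s^{40}$. Suppose that a convex body $K\subset\mathbb R^n$ satisfies $I(K)>2^ne^{-s}$. Then:*

*(a) $\operatorname{iq}(K)\ge n/\Delta$.*

*(b) $K$ has a section through its centroid, of dimension at least $\sqrt n/\Delta$, whose Banach–Mazur distance from a cube is at most $\Delta$.*

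*(c) If $K$ is unconditional, there are a coordinate subspace $E$ with $\dim E\ge n-n/\log n$ and an axis-parallel centred box $B\subset E$ such that $B\subset K\cap E\subset\Delta B$.*

Taking $s=\log n$, the conjecture holds, in the stronger form $I(K)\le 2^n/n$, for every body that fails one of these conclusions with $\Delta=C_0\log^{40}n$. The exponent has not been optimized.

**Corollary 3.** *Let $K$ be the unit ball of an $n$-dimensional normed space whose Rademacher cotype $q$ constant is at most $A$, where $2\le q<\infty$. If $n\ge n_0(q,A)$, then*
$$I(K)\le 2^n\exp\bigl(-n^{1/(100(q+1))}\bigr).$$

Thus the conjecture holds for the unit balls of all subspaces of sufficiently large finite dimension of any Banach space of finite cotype. Examples are $L_p$ and the Schatten classes, for fixed $1\le p<\infty$. The case of $L_1$ gives all high-dimensional polars of zonoids.

We do not prove the conjecture for the remaining, cube-like bodies, even in the unconditional case. Since $I(K\times[-1,1]^m)=2^mI(K)$, removing this exception in high dimensions would prove the conjecture in every dimension.

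### Method

Section 3 sorts boundary points by the volume of a nearby Macbeath region. There are few points with a small region, and points with a large region are illuminated by many directions. This proves Theorem 1 for symmetric bodies and for bodies with large $\operatorname{iq}(K)$.

Section 4 contains the main step towards Theorem 2. If $K$ is hard to illuminate, repeated averaging with random boundary points keeps a uniform point of $K$ roughly uniform. The resulting point is then nearly supported by a hyperplane that also nearly supports the starting point. A heat-flow estimate shows that this forces large surface area.

## 2. Notation and quoted results

Throughout, $n\ge10$ and the centroid of $K$ is $0$. Put
$$\ell=\log n>2,\qquad \varepsilon=1/n,\qquad r=1-5\varepsilon .$$
Then $r\ge1/2$ and $r^n\ge2^{-10}$.

Let $K^\circ$ be the polar body and $\|x\|=\max_{y\in K^\circ}\langle x,y\rangle$ the gauge of $K$. Let $\|x\|_0=\max(\|x\|,\|-x\|)$ be the norm with unit ball $K_0=K\cap(-K)$. We write $|x|$ for the Euclidean norm, $B_2^n$ for its unit ball, $\kappa$ for $\operatorname{vol}(B_2^n)$, and $P_F$ for the orthogonal projection onto a subspace $F$. The random vector $U$ is uniform in $K$, and $G$ is an independent standard Gaussian vector.

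A vector $d$ illuminates $x\in\partial K$ if and only if $\langle d,y\rangle<0$ for all $y\in K^\circ$ with $\langle x,y\rangle=1$.

We use the following known results. The classical ones can be found in [6].

**(F1)** Every convex body $L$ satisfies $\operatorname{vol}(L-L)\le4^n\operatorname{vol}(L)$ (Rogers–Shephard). If its centroid is $0$, then $\operatorname{vol}(L\cap-L)\ge2^{-n}\operatorname{vol}(L)$ (Milman–Pajor), and
$$c^n\kappa^2\le\operatorname{vol}(L)\operatorname{vol}(L^\circ)\le\kappa^2$$
(Bourgain–Milman and Blaschke–Santaló).

**(F2)** Suppose $\operatorname{vol}(K)=1$, and consider the norm $N(v)=|v|\operatorname{vol}_{n-1}(P_{v^\perp}K)$. By Giannopoulos and Papadimitrakis [10],
$$\operatorname{vol}\{N\le1\}\le\frac{4^nn^n}{n!\,\operatorname{iq}(K)^n}\le\Bigl(\frac{4e}{\operatorname{iq}(K)}\Bigr)^n.$$

**(F3)** For every seminorm $q$ and every $k\ge1$, we have $\mathbb P\bigl(q(U)>Ck\,\mathbb Eq(U)\bigr)\le e^{-k}$ (Borell's lemma).

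**(F4)** Suppose $K$ is *isotropic*, meaning that $U$ has identity covariance. Then $B_2^n\subset K$, and every gauge or seminorm $q$ satisfies
$$\frac c\ell\,\mathbb Eq(G)\le\mathbb Eq(U)\le C\ell\,\mathbb Eq(G).$$
The upper bound is due to Eldan and Lehec [8] and the lower bound to Bizeul and Klartag. For this form, which uses [13], see [5, Theorem 1.5 and Corollary 1.6]. In particular,
$$\mathbb E\|G\|_0\le2\,\mathbb E\|G\|\le C\ell.\tag{2}$$

Finally, let $\mu$ be a probability measure and $\check\mu$ its reflection in the origin. Plancherel's theorem gives
$$\|h*\mu\|_{L^2}=\|h*\check\mu\|_{L^2}\qquad(h\in L^2).\tag{3}$$
The use of this reflection to handle non-symmetric bodies is the key idea of Gorodzha [11].

## 3. A covering bound from Macbeath regions

Let $\mathcal N\subset\partial K$ be a maximal set whose pairwise $\|\cdot\|_0$-distances are at least $\varepsilon$. For $x\in\mathcal N$ define
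$$p_x=(1-\varepsilon)x,\qquad M_x=(K-p_x)\cap(p_x-K),\qquad A_x=rK-p_x+M_x,$$
and
$$a(x)=n\left(\frac{\operatorname{vol}(M_x)}{\operatorname{vol}(K)}\right)^{1/n}\le n.$$
The set $p_x+M_x$ is the Macbeath region of $K$ at $p_x$.

**Lemma 4.** *A set of vectors that meets every $A_x$, $x\in\mathcal N$, illuminates $K$. Moreover, $rK-x\subset A_x$.*

*Proof.* Given $x'\in\partial K$, choose $x\in\mathcal N$ with $\|x-x'\|_0\le\varepsilon$. Let $y\in K^\circ$ satisfy $\langle x',y\rangle=1$. Then $\langle p_x,y\rangle\ge(1-\varepsilon)^2\ge1-2\varepsilon$. Since $p_x+M_x\subset K$, every $m\in M_x$ satisfies $\langle m,y\rangle\le2\varepsilon$. Hence every $d\in A_x$ satisfies
$$\langle d,y\rangle\le r-(1-2\varepsilon)+2\varepsilon<0,$$
so $d$ illuminates $x'$.

For the second assertion, $p_x\pm\varepsilon x\in K$ gives $-\varepsilon x\in M_x$. ∎

We use the standard greedy algorithm in the following form.

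**Greedy principle.** Let $Y\subset\mathcal N$ be nonempty. Suppose that for each nonempty $Y'\subset Y$, some vector lies in $A_x$ for at least $\rho\,\#Y'$ of the points $x\in Y'$. Then at most $1+\rho^{-1}\log\#Y$ vectors suffice to meet all $A_x$, $x\in Y$.

Indeed, after $m$ greedy choices at most $e^{-\rho m}\#Y$ sets remain.

For the rest of this section, scale $K$ so that $\operatorname{vol}(K)=1$. The next lemma counts small Macbeath regions by passing to the polar body. This idea comes from Arya, da Fonseca and Mount [3]. We give a full proof of the version we need.

**Lemma 5.** *For $t\ge1$, we have $\#\{x\in\mathcal N:a(x)\le t\}\le(Ct)^{2n}$. In particular, $\log\#\mathcal N\le Cn\ell$.*

*Proof.* Let $Y=\{x\in\mathcal N:a(x)\le t\}$. For $x\in Y$ put $L_x=K-p_x$. Since $L_x\supset\varepsilon K$, we have $L_x^\circ\subset nK^\circ$. Also
$$M_x^\circ=\operatorname{conv}(L_x^\circ\cup-L_x^\circ)\subset L_x^\circ-L_x^\circ .$$
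By (F1), $\operatorname{vol}(L_x^\circ)\ge\kappa^2(cn/t)^n$.

Let $b_x$ be the centroid of $L_x^\circ$, and put $Q_x=(L_x^\circ-b_x)\cap(b_x-L_x^\circ)$. By (F1) again,
$$\operatorname{vol}(Q_x)\ge\kappa^2(cn/t)^n,\qquad\operatorname{vol}(Q_x^\circ)\le(Ct/n)^n.\tag{4}$$
Since $Q_x\subset\frac12(L_x^\circ-L_x^\circ)$ and $\varepsilon K_0\subset L_x\cap-L_x$, we also have $\varepsilon K_0\subset Q_x^\circ$.

The sets $B_x=b_x+\frac12Q_x$ lie in $nK^\circ$. We claim that no point $y$ belongs to more than $(Ct)^n$ of them. Suppose $J=\{x\in Y:y\in B_x\}$ is nonempty, and choose $x\in J$ minimizing $\langle p_x,y\rangle$. For $x'\in J$, the vector $z=p_{x'}-p_x$ lies in $L_x$ and satisfies $\langle z,y\rangle\ge0$. Since $y+\frac12Q_x\subset L_x^\circ$, it follows that $z\in2Q_x^\circ$.

The sets $p_{x'}+\frac\varepsilon4K_0$, $x'\in J$, therefore lie in $p_x+3Q_x^\circ$. They have disjoint interiors, and each has volume at least $(8n)^{-n}$. The claim now follows from (4).

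Summing the volumes of the $B_x$ gives
$$\#Y\cdot\kappa^2(cn/t)^n\le(Ct)^n\operatorname{vol}(nK^\circ)\le(Ct)^nn^n\kappa^2 .\qquad∎$$

Put $D=1$ if $K=-K$, and $D=1+4en/\operatorname{iq}(K)$ otherwise.

**Lemma 6.** *Let $t\ge0$, and let $Y\subset\mathcal N$ be nonempty with $a(x)\ge t$ for all $x\in Y$. Then some vector lies in $A_x$ for at least $c\,2^{-n}\max(1,t/D)\,\#Y$ of the points $x\in Y$.*

*Proof.* Suppose first that $K=-K$. Then $A_x\subset2K$, because $p_x-M_x\subset K$. By the Brunn–Minkowski inequality,
$$\operatorname{vol}(A_x)\ge(r+t/n)^n\ge r^n(1+t).$$
Averaging over $2K$ proves the lemma in this case.

In the general case, let $\rho$ be the largest proportion of the sets $A_x$, $x\in Y$, that have a common point. Let $\xi_x$ be uniform in $M_x$ and independent of $U$. Let $f_x$ be the density of $rU-p_x+\xi_x$, which is supported in $A_x$. Let $f$ be the average of the $f_x$ over $x\in Y$.

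Then $f$ is the density of $rU-Z$, where $Z$ is independent of $U$ and takes values in $K$. By (3), it has the same $L^2$ norm as the density of $rU+Z$, which is supported in $2K$. Hence $\|f\|_{L^2}^2\ge2^{-n}$. On the other hand, Cauchy–Schwarz gives the pointwise bound
$$f^2\le\frac{\rho}{\#Y}\sum_{x\in Y}f_x^2.$$
Therefore
$$\rho\ \ge\ 2^{-n}\Big/\max_{x\in Y}\|f_x\|_{L^2}^2.\tag{5}$$

Let $g(v)=\operatorname{vol}(K\cap(K+v))$. The function $u\mapsto g(uv)$ is log-concave. At $0$ it has value $1$ and right derivative $-N(v)$. Thus $g\le e^{-N}$. If $\xi_x'$ is an independent copy of $\xi_x$, then
$$\|f_x\|_{L^2}^2=r^{-n}\,\mathbb E\,g\Bigl(\frac{\xi_x-\xi_x'}r\Bigr)\le2^{10}\,\mathbb E\,e^{-N(\xi_x-\xi_x')}.$$
The last expectation is at most $1$. If $t>0$, then (F2) gives
$$\mathbb P\bigl(N(\xi_x-\xi'_x)\le u\bigr)\le\min\bigl(1,(Du/t)^n\bigr)\le Du/t .$$
So the expectation is also at most $\int_0^\infty e^{-u}(Du/t)\,du=D/t$. Substituting these bounds in (5) proves the lemma. ∎

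**Proposition 7.** $I(K)\le C\,2^n\,n\log(2D)$.

*Proof.* Split $\mathcal N$ into $Y_0=\{a\le D\}$ and the classes $Y_i=\{2^{i-1}D<a\le2^iD\}$, $i\ge1$. At most $C\ell$ classes are nonempty. By Lemmas 5 and 6 and the greedy principle, the sets $A_x$, $x\in Y_i$, can all be met by
$$1+C\,2^{n-i}\,n\log(C2^iD)$$
vectors. Sum over the nonempty classes and apply Lemma 4. ∎

## 4. Bodies that are hard to illuminate have large surface area

In this section $K$ is isotropic. Let $\nu$ be its outer unit normal, defined almost everywhere on $\partial K$. For a nonzero subspace $F$ put
$$S_F=\frac1{\operatorname{vol}(K)}\int_{\partial K}|P_F\nu|\,d\mathcal H^{n-1}.$$

The point $U/\|U\|$ has density $\langle b,\nu(b)\rangle/(n\operatorname{vol}K)$ at $b\in\partial K$. On the ray through $b$, the gradient of the gauge is $\nu(b)/\langle b,\nu(b)\rangle$. Writing $y_0(u)\in K^\circ$ for the gradient of the gauge at $u$, we obtain
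$$\mathbb E\,|P_F\,y_0(U)|=S_F/n.\tag{6}$$
We also have
$$\tfrac12\le S_F\le n.\tag{7}$$
The upper bound follows from (6) and $K^\circ\subset B_2^n$. For the lower bound, take a unit vector $v\in F$. Then $S_F\ge2\operatorname{vol}_{n-1}(P_{v^\perp}K)/\operatorname{vol}(K)$, which is at least twice the maximum of the density of $\langle U,v\rangle$. A density with variance $1$ has supremum at least $1/\sqrt{12}$.

The next lemma shows that small surface area makes the set of almost supporting functionals at a typical point small.

**Lemma 8.** *Fix a nonzero subspace $F$ and $\eta\ge1/n$, and write $P=P_F$. Define*
$$\Gamma(u)=\{y\in K^\circ:\langle u,y\rangle\ge\|u\|-\eta\},\qquad q_u(x)=\max_{y\in\Gamma(u)}|\langle Px,y\rangle| .$$
*Then the seminorm $\bar q(x)=\mathbb E\,q_U(x)$ satisfies $\mathbb E\,\bar q(G)\le4\sqrt{\eta S_F}$.*

*Proof.* Let $f$ be smooth and $1$-Lipschitz with bounded second derivatives, and put $f_t(x)=\mathbb Ef(x+\sqrt t\,PG)$. Then $\partial_tf_t=\frac12\operatorname{div}(P\nabla f_t)$ and $|\nabla f_t|\le1$. By the divergence theorem,
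$$\frac d{dt}\mathbb Ef_t(U)=\frac1{2\operatorname{vol}(K)}\int_{\partial K}\langle\nabla f_t,P\nu\rangle\le\frac{S_F}2 .$$
The gauge is $1$-Lipschitz because $B_2^n\subset K$. Mollifying it gives
$$\mathbb E\|U+\sigma PG\|-\mathbb E\|U\|\le\sigma^2S_F/2\qquad(\sigma>0).$$

Every $y\in\Gamma(U)$ satisfies $\sigma\langle PG,y\rangle\le\|U+\sigma PG\|-\|U\|+\eta$. Hence
$$\mathbb E\max_{y\in\Gamma(U)}\langle PG,y\rangle\le\inf_{\sigma>0}\Bigl(\frac{\sigma S_F}2+\frac\eta\sigma\Bigr)=\sqrt{2\eta S_F}.$$
Since $y_0(U)\in\Gamma(U)$ almost surely,
$$q_U(G)\le\max_{y\in\Gamma(U)}\langle PG,y\rangle+\max_{y\in\Gamma(U)}\langle-PG,y\rangle+|\langle PG,y_0(U)\rangle| .$$
By (6), $\mathbb E\bar q(G)\le2\sqrt{2\eta S_F}+S_F/n$. Finally, (7) gives $S_F/n\le\sqrt{S_F/n}\le\sqrt{\eta S_F}$. ∎

**Proposition 9.** *Let $K$ be isotropic, let $s\ge\ell$, and suppose $I(K)>2^ne^{-s}$. Then every subspace $F$ with $\dim F\ge n/\ell$ satisfies*
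$$S_F\ge\frac{cn}{s^4\ell^{14}}.$$

*Proof.* Write $P=P_F$.

**Step 1: a measure that no translate covers well.** Put $\rho=2\log(\#\mathcal N)/I(K)$. By Lemma 5, $\rho\le Cn\ell e^s2^{-n}$.

There is a nonempty $Y\subset\mathcal N$ such that no vector lies in more than $\rho\,\#Y$ of the sets $A_x$, $x\in Y$. Otherwise the greedy principle and Lemma 4 would give $I(K)\le1+I(K)/2$, whereas $I(K)\ge n+1$.

Let $\mu$ be the uniform measure on $Y$. Since $rK-x\subset A_x$, we have $\mu(rK-d)\le\rho$ for every $d$. If $h\in L^2$ is supported in $rK$, then Cauchy–Schwarz gives
$$(h*\check\mu)(d)^2\le\rho\int h(d+x)^2\,d\mu(x).$$
Integrating and using (3), we obtain
$$\|h*\mu\|_{L^2}^2\le\rho\,\|h\|_{L^2}^2.\tag{8}$$

**Step 2: repeated averaging.** Let $X_1,X_2,\dots$ have law $\mu$ and be independent of each other and of $U$. Put $\theta=r/(1+r)\in[\frac13,\frac12]$, and define
$$W_0=U,\qquad W_i=\frac{X_i+rW_{i-1}}{1+r}=(1-\theta)X_i+\theta W_{i-1}\in K .$$
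Let $w_i$ be the density of $W_i$. Applying (8) to the density of $rW_{i-1}$ gives
$$\|w_i\|_{L^2}^2\le\rho\,\theta^{-n}\|w_{i-1}\|_{L^2}^2\le e^{Cs}\|w_{i-1}\|_{L^2}^2,$$
since $\theta^{-n}\le2^{n+10}$ and $s\ge\ell$. By Cauchy–Schwarz, every Borel set $A$ therefore satisfies
$$\mathbb P(W_i\in A)\le e^{Cis}\,\mathbb P(U\in A)^{1/2}.\tag{9}$$

By (F4), Jensen's inequality and (2),
$$\mathbb E\|PU\|_0\le C\ell\,\mathbb E\|PG\|_0\le C\ell\,\mathbb E\|G\|_0\le C_1\ell^2,\tag{10}$$
where we may take $C_1\ge1$. Let $j$ be the least integer with $\theta^j\le1/(80C_1\ell^3)$. Then $j\le C\ell$ and $\theta^{-j}\le C\ell^3$. Write
$$W=W_j=V+\theta^jU .$$
Here $V\in(1-\theta^j)K$, and $V$ is independent of $U$.

Put $k=C_2s\ell$, with $C_2\ge1$ large enough that (9) gives
$$\mathbb P(U\in A)\le e^{-k}\ \Longrightarrow\ \mathbb P(W\in A)\le\tfrac1{10}.\tag{11}$$

**Step 3: a linear map that moves $W$ out of $K$.** Put $\delta=3k\ell/n$. If $\delta>1$, then $n<Cs\ell^2$ and the proposition follows from (7). So assume $\delta\le1$, and put
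$$T=\Bigl(1-\frac\delta{4\ell}\Bigr)\mathrm{Id}+\delta P .$$
We use $\log(1+\delta)\ge\delta\log2$, and $\log(1-u)\ge-1.1u$ for $0\le u\le\frac18$. These give
$$\det T\ge\Bigl(1-\frac\delta{4\ell}\Bigr)^n(1+\delta)^{n/\ell}\ge e^{\delta n/(3\ell)}=e^k .$$
Hence $\mathbb P(TU\in K)\le e^{-k}$.

**Step 4: six likely events.** Let $q_u$ and $\bar q$ be as in Lemma 8, with $\eta=C_3k^2\ell^6/n$. The constant $C_3\ge1$ is fixed in Step 5, and the constants in the following list do not depend on it. Each of these events has probability at least $9/10$:

1. $TW\notin K$, by Step 3 and (11).
2. $\|PW\|_0\le Ck\ell^2$, by (10), (F3) and (11).
3. $\theta^j\|PU\|_0\le1/(8\ell)$, by (10) and Markov's inequality.
4. $\bar q(W)\le Ck\ell\sqrt{\eta S_F}$, by Lemma 8, (F4), (F3) and (11).
5. $\bar q(U)\le C\ell\sqrt{\eta S_F}$, by Lemma 8, (F4) and Markov's inequality.
6. $q_U(V)\le10\,\bar q(V)$, by the independence of $U$ and $V$ and Markov's inequality conditional on $V$.

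Fix an outcome at which all six hold.

**Step 5: conclusion.** By event 1, some $y\in K^\circ$ satisfies $\langle TW,y\rangle>1$. Put $\alpha=\langle W,y\rangle\le1$ and $\beta=\langle PW,y\rangle$. The inequality $\langle TW,y\rangle>1$ reads
$$\delta\beta>\frac\delta{4\ell}+\Bigl(1-\frac\delta{4\ell}\Bigr)(1-\alpha).$$
Together with event 2, this gives
$$\beta>\frac1{4\ell},\qquad1-\alpha\le2\delta\beta\le\frac{Ck^2\ell^3}n.\tag{12}$$

Since $\langle V,y\rangle\le1-\theta^j$, we have
$$\langle U,y\rangle\ge1-\theta^{-j}(1-\alpha)\ge1-\frac{Ck^2\ell^6}n.$$
Choose $C_3$ to be at least the last constant $C$. Then $y\in\Gamma(U)$.

By (12) and event 3, $\langle PV,y\rangle=\beta-\theta^j\langle PU,y\rangle\ge1/(8\ell)$. Events 4–6 now yield
$$\frac1{8\ell}\le q_U(V)\le10\bigl(\bar q(W)+\bar q(U)\bigr)\le Ck\ell\sqrt{\eta S_F}\le Ck^2\ell^4\sqrt{S_F/n}.$$
Thus $S_F\ge cn/(k^4\ell^{10})$. Since $k=C_2s\ell$, this is the claim. ∎

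## 5. Proofs of the main results

### Proof of Theorem 2

We may assume that $K$ is isotropic. An unconditional body can be made isotropic by a diagonal map, so this is also legitimate in part (c).

Put $\omega=cs^{-18}\le1$. Since $\ell\le s$, Proposition 9 and (6) give the following statement.

$(*)$ *If $\dim F\ge n/\ell$, then $S_F\ge\omega n$, and some $y\in K^\circ$ satisfies $|P_Fy|\ge\omega$.*

**Part (a).** For $T\in SL_n$,
$$R(T):=\frac{\operatorname{vol}_{n-1}(\partial(TK))}{\operatorname{vol}(K)}=\frac1{\operatorname{vol}(K)}\int_{\partial K}|T^{-\top}\nu|\,d\mathcal H^{n-1}.$$
Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $T^{-\top}$. Their product is $1$. If $F_i$ is the span of the first $i$ right singular vectors, then $R(T)\ge\sigma_iS_{F_i}$.

If $\sigma_1\ge n$, then $R(T)\ge n/2$ by (7). Otherwise take $i=\lceil n/\ell\rceil$. From $1\le\sigma_1^{i-1}\sigma_i^{n-i+1}$ we get $\sigma_i\ge n^{-2/\ell}=e^{-2}$, so $R(T)\ge e^{-2}\omega n$ by $(*)$.

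By (2), the body $C\ell K$ has Gaussian measure at least $1/2$, and hence volume at least $1$. Therefore
$$\operatorname{iq}(K)=\operatorname{vol}(K)^{1/n}\min_TR(T)\ge c\,\omega n/\ell\ge n/\Delta .$$

**Part (b).** We may assume $\sqrt n>\Delta\ge32$, since otherwise a one-dimensional section suffices. Put $\tau=\omega^2/4$.

We first show that every subspace $H$ with $\dim H\ge n/\ell+1$ contains a unit vector $v$ with $\|v\|\ge\tau$ and $\|-v\|\ge\tau$. By $(*)$, choose $y_1\in K^\circ$ with $|P_Hy_1|\ge\omega$, and put $u_1=P_Hy_1/|P_Hy_1|$. Apply $(*)$ to $H\cap u_1^\perp$ to find a unit vector $u_2$ in that subspace and $y_2\in K^\circ$ with $\langle u_2,y_2\rangle\ge\omega$. Note that $\langle u_2,y_1\rangle=0$ and $|y_2|\le1$. The vector $w=\frac\omega2u_1-u_2$ then satisfies
$$\langle w,y_1\rangle\ge\omega^2/2,\qquad\langle-w,y_2\rangle\ge\omega/2,\qquad|w|\le2 .$$
So $v=w/|w|$ has the required property.

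By induction, there are orthonormal vectors $v_i$, $1\le i\le\lceil n/4\rceil$, and functionals $y_i^\pm\in K^\circ$ with $\langle\pm v_i,y_i^\pm\rangle\ge\tau$. We extract a cube by random selection, following Alon–Milman [2] and Talagrand [19].

Let $\delta_i$ be independent Bernoulli variables of mean $n^{-1/2}$, and let $\epsilon_i$ be independent random signs. For $y\in K^\circ\subset B_2^n$ we have $\sum_i|\langle v_i,y\rangle|\le\sqrt n$. Symmetrization and the contraction principle [14], followed by Jensen's inequality and (2), give
$$\mathbb E\sup_{y\in K^\circ}\sum_i\delta_i|\langle v_i,y\rangle|\le1+C\,\mathbb E\Bigl\|\sum_i\epsilon_iv_i\Bigr\|_0\le1+C\,\mathbb E\|G\|_0\le C\ell .$$
By the inequalities of Markov and Chebyshev, there is an index set $J_0$ with $\#J_0\ge\sqrt n/8$ and
$$\sup_{y\in K^\circ}\sum_{i\in J_0}|\langle v_i,y\rangle|\le\Lambda,\qquad\text{where }\Lambda=C\ell\ge1.\tag{13}$$

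Form $J_1$ by keeping each element of $J_0$ independently with probability $\gamma=\tau/(8\Lambda)$. For $i\in J_0$ put
$$Z_i=\sum_{l\in J_1\setminus\{i\}}\bigl(|\langle v_l,y_i^+\rangle|+|\langle v_l,y_i^-\rangle|\bigr).$$
This variable is independent of the event $i\in J_1$, and $\mathbb EZ_i\le\tau/4$ by (13). Hence, for some outcome, the set $J=\{i\in J_1:Z_i\le\tau/2\}$ satisfies
$$\#J\ge\gamma\,\#J_0/2\ge c\sqrt n/s^{37}.$$

For all real coefficients $t_i$ we then have
$$\frac\tau2\max_{i\in J}|t_i|\le\Bigl\|\sum_{i\in J}t_iv_i\Bigr\|\le\Lambda\max_{i\in J}|t_i| .$$
The upper bound is (13). For the lower bound, choose $i$ with $|t_i|$ maximal and test against $y_i^+$ or $y_i^-$, according to the sign of $t_i$. So the section of $K$ by $\operatorname{span}\{v_i:i\in J\}$ is within distance $2\Lambda/\tau\le Cs^{37}$ of a cube.

**Part (c).** Let $K$ be unconditional. The point $(\mathbb E|U_1|,\dots,\mathbb E|U_n|)$ lies in $K$. Its coordinates are at least $c$, by (F3) and $\mathbb EU_i^2=1$. Hence $c[-1,1]^n\subset K$, and so $\sum_i|y_i|\le C_4$ for all $y\in K^\circ$.

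Let $J=\{i:\|e_i\|<\omega^2/C_4\}$. Every $y\in K^\circ$ satisfies $|y_i|\le\|e_i\|$, and therefore $\sum_{i\in J}y_i^2<\omega^2$. By $(*)$, $\#J<n/\ell$.

For $x\in K$ and $i\notin J$, unconditionality gives $|x_i|\le1/\|e_i\|\le C_4\omega^{-2}\le Cs^{36}$. Take $E=\operatorname{span}\{e_i:i\notin J\}$ and $B=E\cap c[-1,1]^n$. ∎

### Proof of Theorem 1

The illumination number is bounded in each dimension, so we may assume $n\ge10$. The symmetric case is Proposition 7 with $D=1$.

In the general case we may assume $I(K)>2^n/n$. Theorem 2(a) with $s=\log n$ gives $D\le C\log^{40}n$. Proposition 7 then gives $I(K)\le C2^nn\log\log n$. ∎

### Proof of Corollary 3

Let $s=n^{1/(100(q+1))}$, which exceeds $\log n$ for large $n$. Suppose $I(K)>2^ne^{-s}$. By Theorem 2(b), the space has a subspace that is $\Delta$-isomorphic to $\ell_\infty^m$, with $m\ge\sqrt n/\Delta$. The cotype inequality, applied to the images of the unit vectors of $\ell_\infty^m$, gives $m^{1/q}\le A\Delta$. Hence
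$$\sqrt n\le A^q\Delta^{q+1}=A^qC_0^{q+1}n^{2/5},$$
which is false for large $n$. ∎
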